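\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\kk}{\Bbbk}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\HC}{\mathrm{HC}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
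\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[The center of modular enveloping algebras]{The center of modular enveloping algebras and the first Kac--Weisfeiler conjecture for algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected affine algebraic group in any characteristic $p>0$. We prove that every simple $\Lie(G)$-module has dimension at most $p^{d/2}$, where $d$ is the largest dimension of a coadjoint orbit. This establishes the first Kac--Weisfeiler conjecture whenever the general coadjoint stabilizer is smooth. If moreover $p$ does not divide its number of components, then the center of the enveloping division ring is generated by its Harish-Chandra center and its $p$-center. Without smoothness, we prove the conjecture under an explicit bound on $p$ which depends only on the root system of $G$.
\end{abstract}

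\maketitle

\section{Introduction}
The theory of enveloping algebras in positive characteristic was founded by Zassenhaus \cite{Zas}. For a restricted Lie algebra $\fg$ of dimension $n$, the elements $x^p-x^{[p]}$ generate the {\em $p$-center} $Z_p(\fg)$, over which $U(\fg)$ is free of rank $p^n$. If $\fg=\Lie(G)$ for an algebraic group $G$, then the center $Z(\fg)$ also contains the {\em Harish-Chandra center} $Z_\HC(\fg):=U(\fg)^G$. For reductive $G$, under mild conditions on $p$, these two subalgebras generate $Z(\fg)$; see \cite{Vel}, \cite{MR}.

In \cite{BT}, Brundan and Topley obtained a theorem of the same shape for the shifted current algebras and the shifted Yangians. Chang and Hu \cite{CH} recast it in terms of parabolic generators, and Topley \cite{Top} had treated the centralizers in types $A$ and $C$. These proofs start from explicit invariants, lift them to central elements, and pass to the associated graded algebra to see that nothing is missing. For a general group there are no such formulas, and two questions arise. Do all invariants of $S(\fg)$ come from central elements, at least after passing to fractions? Is the center then generated by its two natural parts?

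The first question is a conjecture of Weisfeiler and Kac \cite{WK} from 1971, usually stated as follows (see Lemma \ref{lem:lower}). Let $M(\fg)$ be the largest dimension of a simple $\fg$-module, and let $\ind\fg$ be the smallest dimension of a coadjoint stabilizer $\fg_\chi$. The {\em first Kac--Weisfeiler conjecture} asserts that every restricted Lie algebra satisfies
\begin{equation}\label{KW}\tag{KW1}
M(\fg)=p^{\frac12(\dim\fg-\ind\fg)}.
\end{equation}
It is known for completely solvable algebras \cite{WK} and for solvable algebras when $p>2$ \cite{St2}. Premet and Skryabin \cite{PS} proved the inequality $\geq$ in general, and equality when some $\fg_\chi$ is a torus. Martin, Stewart and Topley \cite{MST} proved \eqref{KW} for restricted subalgebras of $\mathfrak{gl}_N$ when $p$ is very large compared with $N$. Tikaradze \cite{Tik} answered the second question for a class of algebraic Lie algebras, again for very large $p$. Recently Shi \cite{Shi} proved \eqref{KW} for $p>\dim\fg$, and Ma \cite{Ma} proved it for the restricted Melikian algebra. We refer to \cite{MP} for the present status of the conjecture.

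Our purpose is to treat both questions for algebraic groups of arbitrary structure, with no lower bound on $p$. Here is a summary of the results, which are stated in full in Theorem \ref{thm:main} and Corollary \ref{cor:rank}. For every connected affine algebraic group $G$ we prove the upper bound in
\begin{equation}\label{eq:intro}
p^{\frac12\max_\chi\dim\fg\cdot\chi}\ \leq\ M(\fg)\ \leq\ p^{\frac12\max_\chi\dim G\cdot\chi};
\end{equation}
the lower bound is that of \cite{PS}. The two bounds coincide when the stabilizer $G_\chi$ of a general $\chi\in\fg^*$ is smooth. So \eqref{KW} holds for all such groups, in every characteristic. If in addition $p$ does not divide the number of components of $G_\chi$, then the second question also has a positive answer after passing to fractions. When $G$ has no characters, this says that $Z(\fg)$ is the normalization of the algebra generated by $Z_\HC(\fg)$ and $Z_p(\fg)$.

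The proof constructs no central elements and uses no structure theory of $G$. The algebra of crystalline differential operators on $G$ is an Azumaya algebra over $T^*G$, by Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}. We evaluate it at the generic point of a component of $\{(g,\chi);~g\cdot\chi=\chi\}$. There it is a matrix algebra of size $p^{\max\dim G\cdot\chi}$ over a division ring. The left and right invariant operators provide $M(\fg)^2$ nonzero orthogonal idempotents in this algebra, and \eqref{eq:intro} follows. The local calculation is modelled on the splitting along conormal bundles in \cite{BMR} and on the Hamiltonian reduction in \cite{BFG}.

For non-smooth stabilizers we use the more classical method of reduction along abelian and Heisenberg ideals. It gives \eqref{KW} once $p$ exceeds a bound depending only on the root system of $G$, whatever the radical. For instance, $p>\ell+2$ suffices if all simple factors have type $A$ and rank at most $\ell$. We do not settle the non-smooth case below this bound, nor the conjecture for arbitrary restricted Lie algebras.

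The article is arranged as follows. Section \ref{sec:restricted} collects the facts we need about the $p$-center and coadjoint stabilizers. In Section \ref{sec:diff} we compute the algebra of differential operators along the zero fiber of a moment map. Section \ref{sec:centers} applies this to the conjugation action and proves the main theorem. Section \ref{sec:nonsmooth} deals with non-smooth stabilizers.

\emph{In all that follows, the ground field $\kk$ is algebraically closed of characteristic $p>0$, Lie algebras are finite dimensional, and algebraic groups are affine and reduced.}

\section{Restricted Lie algebras}\label{sec:restricted}
This section fixes notation and recalls known results. A property holds for a {\em general} point if it holds on a dense open subset.

\subsection{The $p$-center}
Let $\fg$ be a restricted Lie algebra. We write
\[
n:=\dim\fg,\quad r:=\ind\fg,\quad U:=U(\fg),\quad S:=S(\fg)=\kk[\fg^*],\quad F:=\Frac S,
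\]
and abbreviate $Z:=Z(\fg)$ and $Z_p:=Z_p(\fg)$. There is a ring isomorphism $\xi:S\to Z_p$ with $\xi(a)=a^p$ for $a\in\kk$ and $\xi(x)=x^p-x^{[p]}$ for $x\in\fg$. For the PBW filtration we have $\gr U=S$ and $\gr Z_p=S^p$. The {\em reduced enveloping algebra} $U_\chi$ is the quotient of $U$ by the ideal generated by all $\xi(x)-\chi(x)^p$. Put
\[
\cZ_p:=\Frac Z_p,\qquad \cZ:=Z\otimes_{Z_p}\cZ_p,\qquad \cU:=U\otimes_{Z_p}\cZ_p.
\]

\begin{Theorem}[{\cite{Zas}, see also \cite[Chapter 6]{SF}}]\label{thm:Zas}
The domain $Z$ is integrally closed, and $\cU$ is a division algebra with center $\cZ$. Moreover $[\cU:\cZ]=M(\fg)^2$, so that $M(\fg)^2\,[\cZ:\cZ_p]=p^n$.
\end{Theorem}

We also need Jacobson's Galois theory \cite[Chapter IV, \S8]{Jac}. If $E$ is a finitely generated field over $\kk$ and $\fv\subseteq\Der_\kk E$ is a restricted Lie subalgebra, then
\begin{equation}\label{eq:Jac}
[E:E^{\fv}]=p^{\dim_E E\fv}.
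\end{equation}

\begin{Lemma}[{cf. \cite{PS}}]\label{lem:lower}
We have $[\cZ:\cZ_p]\leq p^r$. Equality is equivalent to \eqref{KW}, and also to $\Frac\gr Z=F^\fg$.
\end{Lemma}
\begin{proof}
The rank of $Z$ over $Z_p$ equals the rank of $\gr Z$ over $S^p$, since both are determined by the growth of the filtration of $Z$. Hence $[\cZ:\cZ_p]=[\Frac\gr Z:F^p]$. Now $\gr Z\subseteq S^\fg$, and $[F^\fg:F^p]=p^r$ by \eqref{eq:Jac}. The rest follows from Theorem \ref{thm:Zas}.
\end{proof}

\subsection{Coadjoint stabilizers}\label{subsec:stab}
Now let $\fg=\Lie(G)$, where $G$ is a connected algebraic group. We set
\[
s:=\min_{\chi\in\fg^*}\dim G_\chi=n-\max_{\chi\in\fg^*}\dim G\cdot\chi.
\]
The scheme-theoretic stabilizer of $\chi$ has Lie algebra $\fg_\chi$. Thus $s\leq r$, with equality if and only if the stabilizer of a general $\chi$ is smooth.

Recall the theorem of Rosenlicht \cite{Ro1}, \cite{Ro2}. If a connected algebraic group $H$ acts on an irreducible variety $X$, then $\kk(X)$ is separable over $\kk(X)^H$, and some dense $H$-stable open subset has a geometric quotient with function field $\kk(X)^H$. In particular $F^G$ has transcendence degree $s$, and $[F^pF^G:F^p]=p^s$. Therefore
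\begin{equation}\label{eq:classical}
F^\fg=F^pF^G\qquad\text{if }r=s.
\end{equation}

\begin{Lemma}\label{lem:descent}
Let $H$ and $X$ be as above, and let $\mathcal V$ be an $H$-equivariant vector bundle on $X$. Assume that the stabilizer of a general $x\in X$ is smooth and acts trivially on the fiber $\mathcal V_x$. Then the space of rational sections of $\mathcal V$ is spanned over $\kk(X)$ by invariant sections.
\end{Lemma}
\begin{proof}
After shrinking $X$, the assumption holds at every point, and there is a smooth geometric quotient $X\to B$ with $B$ smooth. The map
\[
a:H\times X\to X\times_BX,\qquad (h,x)\mapsto(x,hx)
\]
is surjective. It is smooth because the orbit maps are separable. The isomorphism $h:\mathcal V_x\to\mathcal V_{hx}$ depends only on $a(h,x)$. As all fiber products involved are reduced, it descends along $a$ to a descent datum for $X\to B$. So $\mathcal V$ is equivariantly isomorphic to the pullback of a bundle on $B$.
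\end{proof}

\section{Differential operators}\label{sec:diff}
\subsection{Weyl algebras}
Let $L$ be a field of characteristic $p$. For $a,b\in L$, let $A_L(a,b)$ be the $L$-algebra with generators $y,\partial$ and relations
\[
[\partial,y]=1,\qquad y^p=a,\qquad \partial^p=b.
\]
It is central simple of dimension $p^2$. If $a=0$ or $b=0$, then it contains a nonzero nilpotent element, so it is isomorphic to $\Mat_p(L)$.

\begin{Lemma}\label{lem:division}
Let $a_1,\dots,a_m$ be $p$-independent elements of a field $E$, and let $L=E(b_1,\dots,b_m,c_1,\dots,c_l)$ be a field of rational functions in independent variables. Then $\bigotimes_{i=1}^mA_L(a_i,b_i)$ is a division algebra.
\end{Lemma}
\begin{proof}
By $p$-independence, $E':=E[y_1,\dots,y_m]/(y_i^p-a_i)$ is a field. Form the skew polynomial ring $E'[c_1,\dots,c_l][\partial_1,\dots,\partial_m]$ with respect to the commuting derivations $\partial/\partial y_i$. It is a domain, and it is free of rank $p^{2m}$ over the central polynomial ring $E[c_j,\partial_i^p]$. The algebra in question is obtained by inverting the nonzero elements of this central subring. Hence it is a finite dimensional domain over $L$.
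\end{proof}

\subsection{Crystalline differential operators}
Let $X$ be a smooth irreducible affine variety of dimension $n$. The algebra $\sD(X)$ of {\em crystalline differential operators} is the enveloping algebra of the tangent Lie algebroid of $X$. A vector field $\theta$ defines a function $\sigma(\theta)$ on $T^*X$. By \cite[\S\S1.3, 2.2]{BMR}, there is a ring isomorphism $\iota$ from $\kk[T^*X]$ onto the center of $\sD(X)$ such that
\[
\iota(f)=f^p\quad(f\in\kk[X]),\qquad \iota(\sigma(\theta))=\theta^p-\theta^{[p]},
\]
and $\sD(X)$ is locally free of rank $p^{2n}$ over its center. For a commutative $\kk[T^*X]$-algebra $R$ we write $\sD_R:=\sD(X)\otimes_\iota R$.

Let $y_1,\dots,y_n$ be \'etale coordinates on an affine open subset $X'\subseteq X$. Denote the dual vector fields by $\partial_i$, and put $\eta_i:=\sigma(\partial_i)$. Then $\partial_i^{[p]}=0$. For every field $L$ over $\kk[T^*X']$ we therefore have
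\begin{equation}\label{eq:local}
\sD_L\cong\bigotimes_{i=1}^nA_L(y_i,\eta_i).
\end{equation}
Indeed, the simple algebra on the right maps to $\sD_L$, and the dimensions agree.

\subsection{The zero fiber of a moment map}
Let a connected algebraic group $H$ act on $X$. The image $\fv$ of $\Lie(H)$ in $\Der_\kk\kk[X]$ is a restricted Lie subalgebra. Let $\mathcal J\subseteq T^*X$ be the set of common zeros of the functions $\sigma(\theta)$, $\theta\in\fv$.

\begin{Proposition}\label{prop:index}
Let $J$ be an irreducible component of $\mathcal J$, with its reduced structure, and let $c$ be its codimension in $T^*X$. Then
\[
\sD_{\kk(J)}\cong\Mat_{p^c}(\Delta)
\]
for a division algebra $\Delta$.
\end{Proposition}
\begin{proof}
Let $Y$ be the closure of the image of $J$ in $X$. Since $H$ is connected, it preserves $J$ and $Y$. So the vector fields in $\fv$ are tangent to $Y$. Let $\rho$ be the largest dimension of the subspace $\fv_y\subseteq T_yY$ which they span, for $y\in Y$. It is attained on a dense open subset $Y^\circ\subseteq Y$.

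The part of $\mathcal J$ lying over $Y^\circ$ is a vector bundle of rank $n-\rho$. It is irreducible and contains a dense subset of the component $J$, so its closure is $J$. Putting $m:=\dim Y-\rho$, we get $\dim J=n+m$ and $c=n-m$.

By \eqref{eq:Jac} we have $[\kk(Y)^\fv:\kk(Y)^p]=p^m$. Choose a $p$-basis $y_1,\dots,y_{m+\rho}$ of $\kk(Y)$ whose first $m$ members lie in $\kk(Y)^\fv$. Lift these functions to the regular local ring $\mathcal O_{X,Y}$, and let $y_{m+\rho+1},\dots,y_n$ be a regular system of parameters of that ring. Then $y_1,\dots,y_n$ are \'etale coordinates on an affine open subset meeting $Y$.

For $\theta\in\fv$, the function $\theta(y_i)$ vanishes on $Y$ unless $m<i\leq m+\rho$. By comparing dimensions, $\fv_y$ is the span of $\partial_{m+1},\dots,\partial_{m+\rho}$ for general $y\in Y$. Thus in $L:=\kk(J)$ we have
\[
\eta_i=0\quad(m<i\leq m+\rho),\qquad y_i=0\quad(i>m+\rho),
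\]
and $L$ is the field of rational functions over $\kk(Y)$ in the remaining $n-\rho$ variables $\eta_i$. The last $n-m$ factors in \eqref{eq:local} are therefore isomorphic to $\Mat_p(L)$. The product of the first $m$ factors is a division algebra by Lemma \ref{lem:division}.
\end{proof}

\section{Centers of $U$ and $\cU$}\label{sec:centers}
We return to the connected group $G$ of Subsection \ref{subsec:stab}, and apply Section \ref{sec:diff} to the conjugation action of $G$ on $X=G$.

\subsection{The regular bimodule}
For $x\in\fg$, let $x^L$ and $x^R$ be the left and right invariant vector fields with value $x$ at the identity. They extend to a homomorphism $u\mapsto u^L$ and an anti-homomorphism $u\mapsto u^R$ from $U$ to $\sD(G)$, with commuting images. Identify $T^*G$ with $G\times\fg^*$ so that
\[
\sigma(x^L)(g,\chi)=\chi(x),\qquad \sigma(x^R)(g,\chi)=(g\cdot\chi)(x).
\]
Conjugation is generated by the vector fields $x^L-x^R$. Hence
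\[
\mathcal J=\{(g,\chi);~g\cdot\chi=\chi\}.
\]
Fix an irreducible component $J$ of $\mathcal J$ containing $\{1\}\times\fg^*$. It maps onto $\fg^*$, so $S\subseteq\kk[J]$. A general fiber of $J\to\fg^*$ is a union of components of $G_\chi$, so $\dim J=n+s$. Proposition \ref{prop:index} gives
\begin{equation}\label{eq:matrix}
\sD_{\kk[J]}\subseteq\sD_{\kk(J)}\cong\Mat_{p^{n-s}}(\Delta).
\end{equation}
The inclusion holds because $\sD_{\kk[J]}$ is locally free over the domain $\kk[J]$.

\begin{Lemma}\label{lem:bimodule}
The following statements hold:
\begin{enumerate}
\item There is a ring homomorphism $\phi:U\otimes_{Z_p}U^{\mathrm{op}}\to\sD_{\kk[J]}$ with $\phi(a\otimes b)=a^Lb^R$. It sends $\xi(f)\otimes1$ to $f$ for all $f\in S$.
\item The space $U$ is a right $\sD_{\kk[J]}$-module with $v\cdot\phi(a\otimes b)=bva$.
\item For $(g,\chi)\in J$, the space $U_\chi$ is a right $\sD_{\kk[J]}$-module with $v\cdot\phi(a\otimes b)=(\Ad(g^{-1})b)\,va$.
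\end{enumerate}
\end{Lemma}
\begin{proof}
We have $\xi(x)^L=\iota(\sigma(x^L))$ and $\xi(x)^R=\iota(\sigma(x^R))$. Both $\sigma(x^L)$ and $\sigma(x^R)$ restrict to $x\in S$ on $J$, which proves (1).

Let $\mathfrak m_g\subseteq\kk[G]$ be the ideal of $g$, and consider the right module $N_g:=\sD(G)/\mathfrak m_g\sD(G)$. Since $\sD(G)=\kk[G]\otimes U^L$, the map $v\mapsto v^L$ identifies $U$ with $N_g$, and $a^L$ acts by right multiplication by $a$. The vector field $x^R-(\Ad(g^{-1})x)^L$ vanishes at $g$, and $x^R$ commutes with $v^L$. So $b^R$ acts by left multiplication by $\Ad(g^{-1})b$.

The central elements $\iota(\mathfrak m_g)$ lie in $\mathfrak m_g$, so they annihilate $N_g$. As $J\supseteq\{1\}\times\fg^*$, the ideal of $J$ lies in $\mathfrak m_1\kk[T^*G]$ and annihilates $N_1$. This gives (2). The quotient $U_\chi$ of $N_g$ is annihilated by the maximal ideal of $(g,\chi)$, which gives (3).
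\end{proof}

\begin{Proposition}\label{prop:bound}
We have $M(\fg)^2\leq p^{n-s}$. If equality holds, then $\phi(z\otimes1)=\phi(1\otimes z)$ for all $z\in Z$.
\end{Proposition}
\begin{proof}
Put $q:=M(\fg)^2$ and $\mathcal E:=\cU\otimes_{\cZ_p}\cU^{\mathrm{op}}$. Inverting the nonzero elements of $S$, we extend $\phi$ to a homomorphism
\[
\phi:\mathcal E\longrightarrow\sD_{\kk[J]}\otimes_SF\subseteq\sD_{\kk(J)}.
\]
By Lemma \ref{lem:bimodule}(2), the algebra $\sD_{\kk[J]}\otimes_SF$ acts on $\cU$. The resulting action of $\mathcal E$ factors through a faithful action of its simple quotient
\[
\cU\otimes_{\cZ}\cU^{\mathrm{op}}\cong\Mat_q(\cZ).
\]

The commutative artinian ring $\cZ\otimes_{\cZ_p}\cZ$ is central in $\mathcal E$. It has a unique primitive idempotent $\epsilon$ which the multiplication map to $\cZ$ sends to $1$. For $z\in\cZ$, put $\delta_z:=z\otimes1-1\otimes z$. The central elements $\epsilon\delta_z$ are nilpotent, and they generate the kernel of $\epsilon\mathcal E\to\Mat_q(\cZ)$. So the diagonal matrix units lift to orthogonal idempotents $e_1,\dots,e_q\in\epsilon\mathcal E$.

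Each $e_i$ acts nontrivially on $\cU$. Hence $\phi(e_1),\dots,\phi(e_q)$ are nonzero orthogonal idempotents of $\sD_{\kk(J)}$, and \eqref{eq:matrix} forces $q\leq p^{n-s}$.

Suppose that $q=p^{n-s}$. Then the $\phi(e_i)$ have rank one over $\Delta$ and their sum is $1$. The element $\phi(e_i\delta_z)$ is nilpotent and lies in the division ring $\phi(e_i)\sD_{\kk(J)}\phi(e_i)$, so it is zero. Summing over $i$ gives $\phi(\delta_z)=0$.
\end{proof}

\subsection{Harish-Chandra center}
Put $Z_\HC:=U^G$ and $\cZ_\HC:=\cU^G$. If $u/\zeta\in\cZ_\HC$ with $u\in U$ and $\zeta\in Z_p$, then differentiating the identity $g(u)\zeta=u\,g(\zeta)$ shows that $u\in Z$. Thus $\cZ_\HC\subseteq\cZ$. Let $Z_\chi$ denote the image of $Z$ in $U_\chi$. The group $G_\chi$ acts on it.

\begin{Lemma}\label{lem:stabilizer}
Assume that $r=s$, and let $\chi\in\fg^*$ be general. Then $G_\chi^\circ$ acts trivially on $Z_\chi$, and $G_\chi$ acts unipotently.
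\end{Lemma}
\begin{proof}
Lemma \ref{lem:lower} shows that equality holds in Proposition \ref{prop:bound}. Apply $\phi(z\otimes1)=\phi(1\otimes z)$ to $1\in U_\chi$ in Lemma \ref{lem:bimodule}(3). We find that $g$ acts trivially on $Z_\chi$ whenever $(g,\chi)\in J$. The fiber of $J$ over $\chi$ contains $1$, and all its components have dimension at least $s$. So it contains $G_\chi^\circ$ when $\dim G_\chi=s$. This proves the first assertion.

For the second, we restrict to the line through $\chi\neq0$. Make $R:=\kk[\tau]$ an algebra over $Z_p$ and over $S^p$ by sending $\xi(x)$ and $x^p$ to $\chi(x)^p\tau$. Give $U_R:=U\otimes_{Z_p}R$ the quotient filtration. By the PBW theorem, $\gr U_R$ is the free $R$-module $S_R:=S\otimes_{S^p}R$. The group $G_\chi$ acts $R$-linearly on $U_R$ and $S_R$.

Let $Z_R$ be the image of $Z$ in $U_R$, and let $Z'\subseteq\gr Z_R$ be the image of $\gr Z$ in $S_R$. For general $\chi$, the modules $U/Z$ over $Z_p$ and $S/\gr Z$ over $S^p$ are locally free at $\chi$. Then $Z_R$ and $Z'$ both have rank $p^r$ over $R$, so $\gr Z_R/Z'$ is a torsion module.

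Choose finitely many generators of the $S^p$-module $\gr Z$. By \eqref{eq:classical}, each has the form $\sum_ja_j^pf_j$ with $a_j\in F$ and $f_j\in F^G$. For general $\chi$, all these functions are regular at $\chi$. Since $G_\chi$ fixes the line $\kk\chi$ pointwise and $S_R$ is torsion-free, $G_\chi$ acts trivially on $Z'$, and hence on $\gr Z_R$. So it acts locally unipotently on $Z_R$, and unipotently on the quotient $Z_\chi$.
\end{proof}

\subsection{The center of $U$}
We can now prove the main result.

\begin{Theorem}\label{thm:main}
Let $G$ be a connected algebraic group of dimension $n$ in any characteristic $p>0$, and let $\fg=\Lie(G)$. Put $r=\ind\fg$ and $s=\min_\chi\dim G_\chi$.
\begin{enumerate}
\item We have $p^s\leq[\cZ:\cZ_p]\leq p^r$, that is, $p^{(n-r)/2}\leq M(\fg)\leq p^{(n-s)/2}$.
\item If the stabilizer of a general $\chi\in\fg^*$ is smooth, or more generally if $r\leq s+1$, then $\fg$ satisfies \eqref{KW} and $\Frac\gr Z=\kk(\fg^*)^\fg$.
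\item If the stabilizer of a general $\chi$ is smooth and $p\nmid|G_\chi/G_\chi^\circ|$, then multiplication gives an isomorphism
\[
\cZ_p\otimes_{\cZ_p^G}\cZ_\HC\cong\cZ.
\]
\item If the assumptions of {\rm(3)} hold and $G$ has no nontrivial characters, then $Z$ is the normalization of the subalgebra generated by $Z_\HC$ and $Z_p$.
\end{enumerate}
\end{Theorem}
\begin{proof}
(1) Combine Theorem \ref{thm:Zas}, Lemma \ref{lem:lower} and Proposition \ref{prop:bound}.

(2) The number $M(\fg)$ is a power of $p$, and $n-r$ is even. So (1) gives \eqref{KW} when $r\leq s+1$, and Lemma \ref{lem:lower} applies.

(3) The Frobenius kernel $G_1$ acts trivially on $Z$, because $\fg$ does. Hence $H:=G/G_1$ acts on $Z$ and $Z_p$. Its action on $\Spec Z_p$ is the Frobenius twist of the coadjoint action of $G$, so its general stabilizers are smooth. On the $H$-stable open subset where $U/Z$ is locally free, $Z$ is an $H$-equivariant vector bundle with fibers $Z_\chi$. By Lemma \ref{lem:stabilizer}, a general stabilizer acts on the fiber by unipotent transformations of order prime to $p$, that is, trivially.

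Lemma \ref{lem:descent} now shows that $\cZ_\HC$ spans $\cZ$ over $\cZ_p$. For injectivity, take a shortest $\cZ_p$-linear relation among invariant elements and normalize one coefficient to be $1$. All its coefficients are then invariant.

(4) Let $z\in\cZ_\HC$. As $U$ is free over the polynomial ring $Z_p$, the $G$-stable ideal $\{\zeta\in Z_p;~\zeta z\in U\}$ is principal. A generator $\zeta$ is a semi-invariant, hence an invariant, and $\zeta z\in Z_\HC$. So $\cZ_\HC=\Frac Z_\HC$. By (3), the algebra generated by $Z_\HC$ and $Z_p$ has fraction field $\cZ$. Finally, $Z$ is finite over this algebra and is integrally closed.
\end{proof}

\begin{Remark}
Smoothness cannot be dropped from (3). Let $G=\mathbb G_m\ltimes\mathbb G_a$, where $\mathbb G_m$ acts with weight $p$. Then $\fg=\kk h\oplus\kk e$ is abelian and $\cZ=\kk(h,e)$. On the other hand $\cZ_\HC=\kk(h)$ and $\cZ_p=\kk(h^p-h,e^p)$.
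\end{Remark}

\begin{Corollary}\label{cor:units}
Let $A$ be any finite dimensional unital associative algebra. Then the conclusions of Theorem \ref{thm:main}{\rm(2)} and {\rm(3)} hold for $G=A^\times$.
\end{Corollary}
\begin{proof}
The stabilizer of $\chi\in A^*$ is an open subscheme of the vector space $\{a\in A;~\chi(ab)=\chi(ba)\text{ for all }b\in A\}$. So it is smooth and connected.
\end{proof}

The shifted current algebra $\fg_\sigma$ of \cite{BT}, \cite{CH} is an associative subalgebra of $\Mat_n(\kk[t])$. Corollary \ref{cor:units} therefore applies to every unital subalgebra of each of its finite dimensional associative quotients.

\begin{Corollary}\label{cor:family}
Let $\mathbf G$ be a smooth affine group scheme over a noetherian domain $R$ of characteristic zero, and let $R\to\kk$ be a homomorphism. If $\Lie(\mathbf G_\kk)$ has the same index as the Lie algebra of the generic fiber, then it satisfies \eqref{KW}.
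\end{Corollary}
\begin{proof}
Stabilizers are smooth in characteristic zero, and their dimension is upper semicontinuous on the $R$-scheme $\Lie(\mathbf G)^*$. Hence $s\geq r$ for the group $\mathbf G_\kk^\circ$.
\end{proof}

\begin{Remark}
For a fixed group scheme, \eqref{KW} was known for all sufficiently large $p$ by \cite[Theorem 1.2]{MST}. For smooth group schemes in mixed characteristic, Corollary \ref{cor:family} replaces this condition by one that can be checked on the structure constants.
\end{Remark}

\section{Non-smooth stabilizers}\label{sec:nonsmooth}
In this section $p>2$, and $\fg$ is any restricted Lie algebra. Put $d(\fg):=\frac12(\dim\fg-\ind\fg)$. Neither $M(\fg)$ nor $d(\fg)$ depends on the $p$-map. We also recall that the quotient of a restricted Lie algebra by any ideal admits a $p$-map \cite[Chapter 2]{SF}.

\subsection{Reduction along the radical}
The two steps in the next proof are not new. The abelian step goes back to \cite{WK}, and both steps are used in \cite{Shi} for $p>\dim\fg$. The point here is that no bound on $\dim\fg$ is needed when only an upper bound for $M(\fg)$ is sought.

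\begin{Lemma}\label{lem:radical}
Suppose that \eqref{KW} fails for $\fg$. Suppose that it holds for all quotients of restricted subalgebras of $\fg$ by abelian ideals, whenever the quotient has smaller dimension than $\fg$. Then the solvable radical of $\fg$ is central, of dimension at most one.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:lower}, there is a simple module $V$ with $\dim V>p^{d(\fg)}$.

Let $\fa$ be an abelian ideal, and let $\lambda\in\fa^*$ be the weight of a common eigenvector in $V$. The restricted subalgebra $\fg_\lambda:=\{x\in\fg;~\lambda([x,\fa])=0\}$ preserves the $\lambda$-eigenspace. So this eigenspace contains a simple module $V_0$ over $\bar\fg:=\fg_\lambda/\ker\lambda$. Put $c:=\dim\fg/\fg_\lambda$. Since $V_0$ generates $V$, we have $\dim V\leq p^cM(\bar\fg)$.

After rescaling, a general linear form on $\bar\fg$ induces $\lambda$ on $\fa$. Extend it to $\chi\in\fg^*$. For the alternating form $\chi([\cdot,\cdot])$, the subspace $\fa$ is isotropic with orthogonal complement $\fg_\lambda$. Hence $d(\fg)\geq c+d(\bar\fg)$. Our assumption now forces $\dim\bar\fg=\dim\fg$. Thus every abelian ideal of $\fg$ lies in the center $\fz$, which has dimension at most one and acts faithfully on $V$.

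Assume that the radical is larger than $\fz$. Then there is an ideal $\fh\supsetneq\fz$ with $\fh/\fz$ abelian. Its center is an abelian ideal of $\fg$, so $\fh=W\oplus\fz$ is a Heisenberg algebra. The subspace $\fg_1:=\{x\in\fg;~[x,W]\subseteq W\}$ is a restricted subalgebra, and $\fg=\fg_1\oplus W$. Write $\dim W=2l$. Taking $\chi$ general on $\fg_1$ and zero on $W$ shows that $d(\fg)\geq l+d(\fg_1)$.

For $w\in W$ we have $(\ad w)^3=0$, so $w^p$ is central in $U(\fg)$. Hence the image $A$ of $U(\fh)$ in $\End V$ is a matrix algebra of size $p^l$. As $p>2$, symmetrized quadratic elements give a Lie algebra homomorphism $\kappa:\fg_1\to\mathfrak{sp}(W)\to A$ with $[\kappa(x),w]=[x,w]$ on $V$. The operators $x-\kappa(x)$ commute with $A$ and define a representation of $\fg_1$. Therefore $V\cong\kk^{p^l}\otimes V_1$ for a simple $\fg_1$-module $V_1$. This gives $\dim V\leq p^{l+d(\fg_1)}\leq p^{d(\fg)}$, a contradiction.
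\end{proof}

\subsection{A bound in terms of the root system}
We use two published results. First, a semisimple Lie algebra with a faithful module of dimension less than $p-1$ is a direct sum of classical simple Lie algebras \cite{St1}. Second, \eqref{KW} holds if some coadjoint stabilizer is a torus \cite[Theorem 4.4]{PS}.

\begin{Theorem}\label{thm:small}
Suppose that $\fg$ has a finite family of modules of dimension less than $p-1$ whose common kernel is solvable. Then $\fg$ satisfies \eqref{KW}.
\end{Theorem}
\begin{proof}
Replace the modules by their composition factors. The radical acts on each of them by scalars, since the usual proof of Lie's theorem works in dimension less than $p$. After subtracting a multiple of the trace, each image is semisimple and the common kernel is exactly the radical. So the hypothesis passes to subalgebras and to quotients by solvable ideals.

Let $\fg$ be a counterexample of least dimension. By Lemma \ref{lem:radical}, its radical is its center $\fz$. By \cite{St1}, $\fg/\fz$ is a subdirect product of classical simple Lie algebras, hence a direct sum of such algebras. It is nonzero, so $p\geq5$.

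Change the $p$-map by a $p$-semilinear map $\fg\to\fz$ so that $\fz$ becomes a torus. Then the preimage $\mathfrak t$ of the standard Cartan subalgebra of $\fg/\fz$ is a torus. Its root spaces $\kk e_\alpha$ are one dimensional, and $[e_\alpha,e_{-\alpha}]\neq0$. Choose $\chi\in\fg^*$ which vanishes on every $e_\alpha$ and on no $[e_\alpha,e_{-\alpha}]$. Then $\fg_\chi=\mathfrak t$, so $\fg$ satisfies \eqref{KW} by \cite{PS}. This is a contradiction.
\end{proof}

For a connected algebraic group $G$ with radical $R(G)$, let $N(G)$ be the largest of the numbers attached by the following table to the simple factors of $G/R(G)$. Put $N(G):=1$ if $G$ is solvable.
\[
\begin{array}{c|c|c|c|c|c|c|c|c}
A_\ell&B_\ell&C_\ell&D_\ell&E_6&E_7&E_8&F_4&G_2\\ \hline
\ell+1&2\ell+1&2\ell&2\ell&27&56&248&26&7
\end{array}
\]

\begin{Corollary}\label{cor:rank}
Let $G$ be a connected algebraic group. If $p>N(G)+1$, then $\Lie(G)$ satisfies \eqref{KW}.
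\end{Corollary}
\begin{proof}
The prime $p$ is very good for each simple factor of $G/R(G)$. Hence $\Lie(G/R(G))$ is a direct sum of simple Lie algebras, each with a faithful module of dimension at most $N(G)$. As $\Lie(R(G))$ is solvable, Theorem \ref{thm:small} applies.
\end{proof}

\begin{Remark}
By Theorem \ref{thm:main} and Corollary \ref{cor:rank}, an algebraic group violating \eqref{KW} would have to satisfy both $p\leq N(G)+1$ and $\dim\fg_\chi\geq\dim G_\chi+2$ for general $\chi$. Our arguments do not exclude such groups.
\end{Remark}

\end{document}
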